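\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\ba}{\mathbf a}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\prim}{\mathrm{prim}}

\begin{document}

\title[Products of cycles and the generalized Hodge conjecture]
{Quadric bundles, products of cycles and the generalized Hodge conjecture}
\author{Claude}
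\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth cubic hypersurface of dimension $m$.
The generalized Hodge conjecture predicts that the primitive cohomology of $X$
is supported in codimension about $m/3$,
while the known cylinder homomorphisms reach only about $\sqrt{6m}$.
We obtain a bound linear in $m$ by passing to the square:
the middle cohomology of $X\times X$ is supported in codimension $[m/2]$,
asymptotically three quarters of the predicted value.
We also prove Voevodsky's nilpotence conjecture
for all cycles on $X$ of dimension or codimension at most $m/4$.
The method is a form of Weyl differencing.
It applies to self-products of any smooth complete intersection,
and lowers by one the degree that governs the bound.
The generalized Hodge conjecture for $X$ itself remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For Fano complete intersections,
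Grothendieck's generalized Hodge conjecture \cite{Gr}
makes a completely explicit prediction,
and in high dimension the known algebraic cycles explain very little of it.
In this paper we show that much more can be reached
when the variety is replaced by a self-product.

Let $X\subset\PP^n$ be a smooth complex complete intersection
of multi-degree $\ba=(a_1,\dots,a_r)$,
where $2\le a_1\le\dots\le a_r$ and $\sum a_i\le n$.
We put
$$
m:=n-r,\qquad d:=a_r,\qquad
\kappa:=\Bigl[\frac{n-\sum a_i}{d}\Bigr]+1 .
$$
The primitive cohomology $H^m_{\prim}(X,\Q)$ has Hodge coniveau $\kappa$
\cite[Expos\'e XI]{SGA}.
It should therefore be supported on a closed subset of codimension $\kappa$.
A companion conjecture \cite[Conjecture 1.9]{Pa}
asserts that the rational Chow group $\CH_j(X)$ is one-dimensional for $j<\kappa$.
For a fixed multi-degree, $\kappa$ grows linearly with $n$.

Shimada \cite{Sh} verified the first prediction for general $X$
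by means of cylinder homomorphisms when $\kappa=1$, when $d=2$,
and for a finite list of further pairs $(n,\ba)$.
Bounds valid in all dimensions are due to
Paranjape \cite{Pa}, Lewis \cite{Le}, Esnault, Levine and Viehweg \cite{ELV},
Otwinowska \cite{Ot}, and Hirschowitz and Iyer \cite{HI}.
They all come from linear subspaces,
and for $d\ge3$ the best of them have order $n^{1/(d-1)}$.
For a cubic hypersurface, the best bound that we know of is
\begin{equation}\label{eq:lewis}
\bigl[\sqrt{6m+37}\,\bigr]-6,
\end{equation}
against $\kappa=[(m+1)/3]$; see \cite{Le} and \cite[Lemma 3.15]{BL}.
Voisin has constructed special hypersurfaces for which
the conjectured bound holds \cite{Vo96},
proposed an approach to the case $\kappa=2$ \cite{Vo10},
and related the two conjectures \cite{Vo15}.

Applying \eqref{eq:lewis} to each factor of the square of a cubic
again gives a bound of order $\sqrt m$.
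Our first result replaces it by a linear one.
Recall that a cycle $z$ is \emph{smash-nilpotent}
if some exterior power $z\times\dots\times z$ is rationally equivalent to zero.
Voevodsky \cite{Voe} conjectured that every numerically trivial cycle
with rational coefficients has this property;
see \cite{Ka} for a survey of known cases.

\begin{theorem}\label{thm:cubic}
Let $X$ be any smooth cubic hypersurface of dimension $m\ge1$.
\begin{enumerate}
\item The group $H^{2m}(X\times X,\Q)$ is supported in codimension $[m/2]$.
\item Let $z$ and $z'$ be numerically trivial cycles on $X$.
If $\dim z+\dim z'<[m/2]$, or if $\codim z+\codim z'\le[m/2]$,
then $z\times z'=0$ in the rational Chow group of $X\times X$.
\item Voevodsky's conjecture holds for the cycles on $X$
of dimension at most $m/4$, and for those of codimension at most $(m+2)/4$.
\item If $m\ge4$, the middle cohomology $H^{2m-4}(F,\Q)$
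of the variety $F$ of lines on $X$ is supported in codimension $[m/2]-2$.
\end{enumerate}
\end{theorem}

The codimension predicted in (1) is $2[(m+1)/3]$,
so we obtain asymptotically three quarters of it.
Assertion (3) covers about half of the Chow groups of $X$,
whereas the bounds quoted above give $O(\sqrt m)$ of them.
As far as we know, these are the first bounds of the conjectured order of growth
that hold for a general hypersurface of degree at least three.

Theorem~\ref{thm:cubic} follows from Main Theorem, stated in \S\ref{sec:statement}.
It says that the square of a hypersurface of degree $d$
satisfies, up to a shift by one, the bound known for hypersurfaces of degree $d-1$.
A similar statement holds for a suitable power of any complete intersection.
Thus the order $n^{1/(d-1)}$ is replaced by $n^{1/(d-2)}$ for every $d\ge3$.

We should be clear about what is not proved.
We do not obtain the generalized Hodge conjecture for $X$,
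and we do not improve the known bounds for $X$ itself.
Our results concern self-products of $X$,
the variety of lines on a cubic,
and cycles on $X$ up to nilpotence.

The proof is short, and its ingredients are classical.
If $f$ is the equation of a hypersurface $X$,
the inductive structure of Shioda and Katsura \cite{SK}
carries the primitive cycles of $X\times X$ to the hypersurface $f(x)=f(x')$.
Along each translate of the diagonal, this equation becomes $f(y+u)=f(y)$,
which has degree at most $d-1$ in $y$.
For a cubic we get a fibration in quadrics,
and for quadrics a linear bound is available.
This step is the differencing of Weyl.
In geometry it has been used to bound dimensions and weights in the circle method
(see \cite{BrS,Bu}); here it is used to bound coniveau.
The passage from the fibers to the total space is as in Vial \cite{Vi},
and the passage from Chow groups to cohomology is due to
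Bloch and Srinivas \cite{BS} and Paranjape \cite{Pa}.

In \S\ref{sec:cyl} we explain how the vanishing of Chow groups
produces cylinder homomorphisms.
The differencing is carried out in \S\ref{sec:diff},
and Main Theorem is proved in \S\ref{sec:proof}.
In \S\ref{sec:cubic} we deduce Theorem~\ref{thm:cubic}
and compare it with the conjecture.

\smallskip
\noindent{\bf Conventions.}
(1) Chow groups, cohomology groups and equivalence relations on cycles
are taken with rational coefficients, and $\CH_j=0$ for $j<0$.
We use the intersection theory of \cite{Fu}.
(2) Schemes are separated and of finite type over a field containing $\C$.
The field is $\C$ unless another one is named.
(3) A cohomology class is \emph{supported in codimension $c$}
if it vanishes on the complement of a Zariski closed subset
of codimension at least $c$.
(4) The integer part of $x$ is written $[x]$.

\section{Statement of Main Theorem}\label{sec:statement}

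For $n\ge2$ we put $\nu_2(n):=[n/2]$.
For $e\ge3$, we let $\nu_e(n)$ be the largest integer $l\ge0$ such that
\begin{equation}\label{eq:nu}
l\,(n-l+1)+1\ \ge\ \binom{e+l}{l}.
\end{equation}
For $l\ge1$ this inequality reads $n\ge l-1+\bigl(\binom{e+l}{l}-1\bigr)/l$.
The right-hand side increases with $l$ and is at least $l+2$.
Hence \eqref{eq:nu} holds for all $l\le\nu_e(n)$, and
\begin{equation}\label{eq:nubound}
\nu_e(n)\le n-1\qquad(e\ge2).
\end{equation}
For fixed $e\ge3$ we have $\nu_e(n)\sim(e!\,n)^{1/(e-1)}$ as $n\to\infty$.
The number \eqref{eq:lewis} is $\nu_3(m+1)$.

The following result is known.

\begin{theorem}\label{thm:known}
Let $K$ be an algebraically closed field of characteristic zero,
and let $H\subset\PP^n_K$ be defined by a non-zero form of degree $e\ge2$.
Then $\CH_j(H)$ is one-dimensional for $0\le j<\nu_e(n)$.
\end{theorem}

No smoothness is assumed here.
For $e\ge3$, this is the case of one equation in
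\cite[Theorem 1.5 and \S1.7]{HI},
which extends \cite{Ot} to arbitrary hypersurfaces.
Only the case $e=2$ is needed for Theorem~\ref{thm:cubic}, and we recall its proof.
The quadric $H$ is a cone with vertex $\PP^{s-1}$
over a smooth, possibly empty, quadric $Q\subset\PP^{n-s}$.
The complement of the vertex is a vector bundle of rank $s$ over $Q$.
Let $2j<n-1$.
If $j<s$, then $\CH_j(H)$ is spanned by a $j$-plane in the vertex.
If $j\ge s$, then $\CH_j(H)\cong\CH_{j-s}(Q)$,
which is one-dimensional because $2(j-s)<\dim Q$.

Now let $X\subset\PP^n$ be a smooth complete intersection of multi-degree $\ba$,
with $m=n-r\ge1$ and $d=a_r\ge3$.
Let $t$ be the number of indices $i$ with $a_i=d$.
We define integers $k$ and $c$ by
\begin{equation}\label{eq:kc}
\begin{array}{lll}
k:=2, & c:=\nu_{d-1}(n+1)-1 & \text{if } r=1,\\[3pt]
k:=t+1,\quad & c:=\nu_{d-1}(n+1)+1-2rk\quad & \text{if } r\ge2 .
\end{array}
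\end{equation}
Let $h$ be the hyperplane class of $X$, and put
$$
\pi:=[\Delta_X]-\frac1{\deg X}\sum_{i=0}^m h^i\times h^{m-i}
\ \in\ \CH_m(X\times X).
$$
This is a symmetric idempotent correspondence.
It projects the cohomology of $X$ onto $H^m_{\prim}(X,\Q)$,
kills the powers of $h$, and fixes every cycle of degree zero.
We denote by $\Pi:=\pi\times\dots\times\pi$ the induced correspondence on $X^k$.

\begin{maintheorem}
Suppose that $c\ge0$. Then the following hold.
\begin{enumerate}
\item We have $\Pi_*\CH_j(X^k)=0$ for all $j<c$.
\item The subspace $H^m_{\prim}(X,\Q)^{\otimes k}$ of $H^{km}(X^k,\Q)$
is supported in codimension $c$.
It is the image of the cylinder homomorphism
$H^{km-2c}(B,\Q)\to H^{km}(X^k,\Q)$
of a family of $c$-dimensional cycles on $X^k$,
parameterized by a smooth projective scheme $B$ of pure dimension $km-2c$.
\item Let $z_1,\dots,z_k$ be numerically trivial cycles on $X$.
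If $\sum\dim z_p<c$, or if $\sum\codim z_p\le c$,
then $z_1\times\dots\times z_k=0$ in $\CH_*(X^k)$.
\item A numerically trivial cycle $z$ on $X$ is smash-nilpotent
if $k\dim z\le c$, or if $k\codim z\le c+1$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Fix $\ba$ and let $n\to\infty$. Then $k$ is constant, and
$$
c\sim n/2\quad\text{if } d=3,\qquad\qquad
c\sim\bigl((d-1)!\,n\bigr)^{1/(d-2)}\quad\text{if } d\ge4 .
$$
In particular the bound is linear in $n$
for all complete intersections of cubics and quadrics.
\end{remark}

\section{Small Chow groups and cylinder homomorphisms}\label{sec:cyl}

In this section, $W$ is a smooth connected projective variety of dimension $w$,
and $\Pi\in\CH_w(W\times W)$ is any symmetric idempotent correspondence.
We assume that
$$
\Pi_*\CH_j(W)=0\quad\text{for all } j<c,\qquad\text{where } 0\le c\le w .
$$
The arguments are those of \cite{BS,Pa}.
We include them in the form that we need.

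\begin{proposition}\label{prop:dec}
There exist a smooth projective scheme $T$ of pure dimension $w-c$,
a morphism $g:T\to W$, and a class $\Gamma\in\CH_w(T\times W)$ such that
$$
\Pi=(g\times\id)_*\Gamma\qquad\text{and}\qquad\Pi\circ\Gamma=\Gamma .
$$
In particular, on Chow groups and on cohomology, we have
\begin{equation}\label{eq:factor}
\Pi_*=\Gamma_*\circ g^*=g_*\circ\Gamma^* .
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $c$. For $c=0$, take $T=W$ and $\Gamma=\Pi$.
Let $(T,g,\Gamma)$ be given for $c-1$.
For every closed point $b\in T$,
the class $\Gamma_*[b]$ lies in $\Pi_*\CH_{c-1}(W)$, and hence is zero.
By the theorem of Bloch and Srinivas (\cite{BS}, \cite[Theorem 3.1]{VoB}),
the class $\Gamma$ is supported on $D\times W$ for a divisor $D\subset T$.
Let $T'$ be a resolution of $D$, and $g':T'\to W$ the induced morphism.
Since the coefficients are rational,
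$\Gamma$ is the push-forward of a class $\Gamma'\in\CH_w(T'\times W)$.
Then $(T',g',\Pi\circ\Gamma')$ has the required properties,
because $\Pi\circ\Pi=\Pi$.
The first equality in \eqref{eq:factor} is the projection formula,
and the second follows by transposition.
\end{proof}

\begin{corollary}\label{cor:cyl}
The space $M:=\Pi_*H^w(W,\Q)$ is supported in codimension $c$.
If $M\ne0$, it is the image of the cylinder homomorphism
of a family of $c$-dimensional cycles,
parameterized by a smooth projective scheme $B$ of pure dimension $w-2c$.
\end{corollary}

\begin{proof}
By \eqref{eq:factor}, $M$ is supported on $g(T)$,
and $\Gamma^*:M\to H^{w-2c}(T,\Q)$ is injective.
If $M\neq0$, it follows that $w\ge2c$.
Let $B\subset T$ be a smooth intersection of $c$ very ample divisors,
and $\Gamma_B$ the restriction of $\Gamma$ to $B\times W$.
By the weak Lefschetz theorem, $\Gamma_B^*$ is still injective on $M$.
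Its transpose $\Gamma_{B*}:H^{w-2c}(B,\Q)\to H^w(W,\Q)$
takes values in $M$, since $\Pi\circ\Gamma=\Gamma$.
The intersection form is non-degenerate on $M$,
because $\Pi$ is a symmetric idempotent.
Hence the image of $\Gamma_{B*}$ is $M$.
\end{proof}

\begin{corollary}\label{cor:nil}
Let $z$ be a numerically trivial cycle on $W$ with $\Pi_*z=z$.
\begin{enumerate}
\item If $\dim z<c$ or $\codim z\le c$, then $z=0$.
\item If $\dim z=c$ or $\codim z=c+1$, then $z$ is algebraically trivial.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:factor}, we have $z=\Gamma_*(g^*z)=g_*(\Gamma^*z)$.
The classes $g^*z$ and $\Gamma^*z$ on $T$ are numerically trivial.
The first has dimension $\dim z-c$, and the second has codimension $\codim z-c$.
A numerically trivial class vanishes
if its dimension is negative or its codimension is at most $0$.
It is algebraically trivial if it is a zero-cycle or a divisor.
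\end{proof}

\section{Differencing}\label{sec:diff}

We call a scheme $Y$ over a field $K$ \emph{$l$-thin}
if $\CH_j(Y)=0$ for all $j<l$.
An open subscheme of an $l$-thin scheme is $l$-thin.
If $Y_{\overline K}$ is $l$-thin then so is $Y$,
since extension of scalars is injective on rational Chow groups.

\begin{lemma}\label{lem:fib}
Let $\varphi:Y\to S$ be a morphism of schemes over $K$.
If the fiber $Y_s$ over every scheme-theoretic point $s\in S$ is $l$-thin,
then $Y$ is $l$-thin.
\end{lemma}

\begin{proof}
Let $Z\subset Y$ be a subvariety of dimension $j<l$.
Let $S'$ be the closure of $\varphi(Z)$, and $s$ its generic point.
We show that $[Z]=0$ by induction on $e:=\dim S'$.
The group $\CH_{j-e}(Y_s)$ is zero,
and it is the direct limit of the groups $\CH_j(\varphi^{-1}(U))$
over the non-empty open subsets $U\subset S'$.
By the localization sequence,
$Z$ is rationally equivalent to a cycle
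lying over a proper closed subset of $S'$.
If $e=0$, this cycle is zero.
Otherwise the induction hypothesis applies to its components.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $G\in K[y_0,\dots,y_n]$ be any polynomial of degree at most $e$, where $e\ge2$.
Then the subscheme $\{G=0\}$ of $\A^{n+1}_K$ is $\nu_e(n+1)$-thin.
\end{lemma}

\begin{proof}
We may assume that $K$ is algebraically closed.
Let $0\le j<\nu_e(n+1)$, so that $j\le n-1$ by \eqref{eq:nubound}.
If $G=0$, the assertion follows from $\CH_j(\A^{n+1}_K)=0$.
Otherwise, $y_\infty^e\,G(y/y_\infty)$ is a non-zero form of degree $e$.
It defines a hypersurface $H\subset\PP^{n+1}_K$,
and $\{G=0\}$ is the complement in $H$ of $H_\infty:=H\cap\{y_\infty=0\}$.
Since $\dim H_\infty\ge n-1$, there is a $j$-dimensional subvariety of $H_\infty$.
It has positive degree,
so its class spans $\CH_j(H)$ by Theorem~\ref{thm:known}.
Hence $\CH_j(H\setminus H_\infty)=0$.
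\end{proof}

We return to the notation of \S\ref{sec:statement}.
Let $f_1,\dots,f_r$ be the equations of $X$, with $\deg f_i=a_i$, and put
$$
V:=\C^{n+1},\qquad \nu:=\nu_{d-1}(n+1).
$$
The next two propositions are the differencing step,
for a hypersurface and for a complete intersection respectively.

\begin{proposition}\label{prop:diff1}
Suppose that $r=1$, and write $f=f_1$.
Let $Y\subset\PP(V\oplus V)$ be the hypersurface $f(v)=f(v')$,
and let $\Lambda\subset Y$ be the linear subspace $v=v'$.
Then $Y\setminus\Lambda$ is $\nu$-thin.
\end{proposition}

\begin{proof}
Consider the projection $Y\setminus\Lambda\to\PP(V)$ given by $[v:v']\mapsto[v-v']$.
Let $s$ be a point of $\PP(V)$ with residue field $K$,
represented by a vector $u\in V\otimes K$.
The fiber over $s$ consists of the points $[y+u:y]$ of $Y$.
It is therefore isomorphic to
$$
\{\,y\in\A^{n+1}_K\mid f(y+u)-f(y)=0\,\}.
$$
The polynomial $f(y+u)-f(y)$ has degree at most $d-1$ in $y$.
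The assertion follows from Lemmas~\ref{lem:affine} and~\ref{lem:fib}.
\end{proof}

For $\lambda=(\lambda_{pi})\in K^{kr}$ and $x=(x_1,\dots,x_k)\in V^k_K$, we put
$$
F_\lambda(x):=\sum_{p=1}^k\sum_{i=1}^r\lambda_{pi}\,f_i(x_p).
$$

\begin{proposition}\label{prop:diff2}
Suppose that $k=t+1$.
For every field $K\supset\C$ and every $\lambda\in K^{kr}$,
the subscheme $\{F_\lambda=0\}$ of $V^k_K$ is $\nu$-thin.
\end{proposition}

\begin{proof}
We may assume that $K$ is algebraically closed.
The $k$ forms
$$
\phi_p:=\sum_{i\,:\,a_i=d}\lambda_{pi}f_i\qquad(p=1,\dots,k)
$$
lie in a vector space of dimension at most $t<k$.
So they satisfy a non-trivial linear relation.
Extracting $d$-th roots of its coefficients,
we write it as $\sum_p s_p^d\,\phi_p=0$ with $(s_1,\dots,s_k)\ne0$.
For any $x$ with coordinates in an extension of $K$, consider the polynomial
$$
y\ \longmapsto\ F_\lambda(x_1+s_1y,\dots,x_k+s_ky).
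$$
Its homogeneous part of degree $d$ is $\sum_p s_p^d\,\phi_p(y)=0$,
so its degree is at most $d-1$.
Let $L\subset V^k_K$ be the $(n+1)$-dimensional subspace
of the vectors $(s_1y,\dots,s_ky)$.
By Lemma~\ref{lem:affine}, every fiber of the projection
$\{F_\lambda=0\}\to V^k_K/L$ is $\nu$-thin.
We conclude by Lemma~\ref{lem:fib}.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We begin with a description of some classes killed by $\pi$.

\begin{lemma}\label{lem:kill}
Let $S$ be a smooth projective variety.
The correspondence $\pi\times\Delta_S$ kills the following classes on $X\times S$:
\begin{enumerate}
\item the restriction of any class on $\PP^n\times S$;
\item the class $h^r\cdot\alpha$, for any $\alpha\in\CH_*(X\times S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the projective bundle formula,
a class of the first kind is a sum of classes $h^i\times\beta$,
and $\pi_*h^i=0$.
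Let $\iota:X\times S\to\PP^n\times S$ be the inclusion.
The self-intersection formula gives
$\iota^*\iota_*\alpha=(\deg X)\,h^r\cdot\alpha$.
So (2) follows from (1).
\end{proof}

Lemma~\ref{lem:kill} applies to each factor of $X^k$,
and $\Pi$ is the composite of the commuting correspondences
that act as $\pi$ on one factor.
We write $h_p$ for the hyperplane class of the $p$-th factor.

\begin{proposition}\label{prop:hyp}
If $r=1$, then $\Pi_*\CH_j(X\times X)=0$ for all $j<\nu-1$.
\end{proposition}

\begin{proof}
Let $\mathcal P\to\PP^n\times\PP^n$ be the $\PP^1$-bundle
$$
\mathcal P:=\bigl\{\,([x],[x'],[v:v'])\in\PP^n\times\PP^n\times\PP(V\oplus V)
\ \big|\ v\in\C x,\ v'\in\C x'\,\bigr\},
$$
and let $\widetilde Y\subset\mathcal P$ be the divisor $f(v)=f(v')$.
In local coordinates $v=sx$ and $v'=s'x'$, its equation is
$$
s^df(x)=s'^{\,d}f(x').
$$
Let $E$ and $E'$ be the closed subschemes $\{s'=0\}$ and $\{s=0\}$ of $\widetilde Y$.
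The projection to $\PP^n\times\PP^n$ identifies them
with $X\times\PP^n$ and $\PP^n\times X$.
The complement of $E\cup E'$ is identified with
the open subset $\{v\ne0,\ v'\ne0\}$ of $Y$, which contains $\Lambda$.
Since $X$ is smooth, so is $Y$,
and the local equation shows that $\widetilde Y$ is smooth along $E$ and $E'$ as well.

Let $P$ be the restriction of $\mathcal P$ to $X\times X$.
It is a smooth divisor of $\widetilde Y$.
We denote by $i:P\to\widetilde Y$ the inclusion
and by $q:P\to X\times X$ the projection.
There is an exact sequence
$$
0\to N_{P/\widetilde Y}\to q^*N_{X\times X/\PP^n\times\PP^n}
\to\OO_{\mathcal P}(\widetilde Y)|_P\to0 .
$$
Hence $N_{P/\widetilde Y}$ has degree $-d$ on the fibers of $q$.
By the self-intersection formula,
\begin{equation}\label{eq:self1}
q_*\,i^*\,i_*\,q^*z=-d\,z\qquad\text{for all } z\in\CH_j(X\times X).
\end{equation}

Now let $0\le j<\nu-1$.
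By Proposition~\ref{prop:diff1},
the complement of $E\cup E'\cup\Lambda$ in $\widetilde Y$ is $\nu$-thin.
Therefore $\CH_{j+1}(\widetilde Y)$ is spanned by classes
coming from $E$, $E'$ and $\Lambda$.
In view of \eqref{eq:self1},
it suffices to show that $\Pi_*q_*i^*$ kills each of these.

The divisor $P$ cuts out on $E=X\times\PP^n$ the Cartier divisor $X\times X$.
So $q_*i^*$ sends a class coming from $E$ to its restriction to $X\times X$.
This is killed by $\Pi$, by Lemma~\ref{lem:kill}\,(1).
The same argument applies to $E'$.

The divisor $P$ cuts out on $\Lambda=\PP^n$ the Cartier divisor $X$,
which $q$ maps isomorphically onto the diagonal.
So $q_*i^*$ sends a $(j+1)$-plane of $\Lambda$ to $h_1^{m-j}\cdot[\Delta_X]$.
By \eqref{eq:nubound} we have $j\le\nu-2\le n-2<m$.
Hence this class is killed by $\Pi$, by Lemma~\ref{lem:kill}\,(2).
\end{proof}

For complete intersections we use the Cayley trick.

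\begin{proposition}\label{prop:ci}
If $k=t+1$, then $\Pi_*\CH_j(X^k)=0$ for all $j<\nu+1-2rk$.
\end{proposition}

\begin{proof}
Put $R:=kr$ and $U:=(V\setminus\{0\})^k$.
Let $Z\subset U$ be defined by the $R$ equations $f_i(x_p)=0$.
Since $X$ is smooth,
the differentials of these equations are linearly independent along $Z$.
Consider
$$
\mathcal Y:=\{\,(x,[\lambda])\in U\times\PP^{R-1}\mid F_\lambda(x)=0\,\}.
$$
This scheme is smooth.
Indeed, the derivative of $F_\lambda(x)$ with respect to $\lambda$
is non-zero if $x\notin Z$,
and the derivative with respect to $x$ is non-zero if $x\in Z$.
By Proposition~\ref{prop:diff2},
every fiber of $\mathcal Y\to\PP^{R-1}$ is an open subscheme of a $\nu$-thin scheme.
So $\mathcal Y$ is $\nu$-thin by Lemma~\ref{lem:fib}.

Let $i:Z\times\PP^{R-1}\to\mathcal Y$ be the inclusion,
and $q:Z\times\PP^{R-1}\to Z$ the projection.
The normal bundle of $i$ is the kernel of the tautological surjection
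$\OO^{\oplus R}\to\OO(1)$.
It has rank $R-1$, and its top Chern class is $(-c_1(\OO(1)))^{R-1}$.
Hence
$$
q_*\,i^*\,i_*\,q^*z=(-1)^{R-1}z\qquad\text{for all } z\in\CH_j(Z).
$$
The class $i_*q^*z$ has dimension $j+R-1$.
It follows that $\CH_j(Z)=0$ for $j<\nu+1-R$.

The natural map $Z\to X^k$ is the product of the $k$ multiplicative torsors
associated with the tautological line bundles.
Therefore
$$
\CH_{j+k}(Z)\cong\CH_j(X^k)\Big/\sum_{p=1}^k h_p\cdot\CH_{j+1}(X^k),
$$
and we obtain
\begin{equation}\label{eq:div}
\CH_j(X^k)=\sum_{p=1}^k h_p\cdot\CH_{j+1}(X^k)
\qquad\text{for } j<\nu+1-kr-k .
\end{equation}

Suppose that $j<\nu+1-2rk$.
Then \eqref{eq:div} holds in each of the dimensions $j,\,j+1,\dots,\,j+k(r-1)$.
So every class in $\CH_j(X^k)$ is a sum of multiples of monomials
of degree $k(r-1)+1$ in $h_1,\dots,h_k$.
Each such monomial is divisible by $h_p^r$ for some $p$.
By Lemma~\ref{lem:kill}\,(2), the class is killed by $\Pi$.
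\end{proof}

\begin{proof}[Proof of Main Theorem]
Assertion (1) is Proposition~\ref{prop:hyp} if $r=1$,
and Proposition~\ref{prop:ci} if $r\ge2$.
By \eqref{eq:nubound} we have $c\le m$,
so the results of \S\ref{sec:cyl} apply to $W=X^k$.
The space $\Pi_*H^{km}(X^k,\Q)=H^m_{\prim}(X,\Q)^{\otimes k}$
is non-zero because $d\ge3$.
Thus (2) follows from Corollary~\ref{cor:cyl}.

A numerically trivial cycle on $X$ has degree zero, and so is fixed by $\pi$.
Hence $z_1\times\dots\times z_k$ is numerically trivial and fixed by $\Pi$.
Assertion (3) now follows from Corollary~\ref{cor:nil}\,(1).

Under the hypothesis of (4), Corollary~\ref{cor:nil} shows that
the $k$-th exterior power of $z$ is algebraically trivial.
By the theorem of Voevodsky \cite[Corollary 3.3]{Voe}
and Voisin \cite[Lemma 2.3]{Vo94},
an algebraically trivial cycle on a smooth projective variety is smash-nilpotent.
So a power of $z$ is smash-nilpotent, and hence so is $z$.
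\end{proof}

\section{The generalized Hodge conjecture for cubics}\label{sec:cubic}

In this section, $X$ is a smooth cubic hypersurface of dimension $m=n-1$.
Then
$$
k=2\qquad\text{and}\qquad c=\nu_2(m+2)-1=[m/2].
$$
The polynomial $f(y+u)-f(y)$ of Proposition~\ref{prop:diff1}
has quadratic part $\sum u_i\,\partial f/\partial y_i$,
which is the polar quadric of $X$ with respect to $u$.

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Assertion (2) is Main Theorem\,(3).
For integers $j$ and $i$, the inequalities $2j\le[m/2]$ and $2i\le[m/2]+1$
are equivalent to $4j\le m$ and $4i\le m+2$.
So (3) follows from Main Theorem\,(4).

For the other two assertions we use the following observation.
Let $\Theta$ be a correspondence from $S$ to $W$,
where both are smooth and projective,
and suppose that $\Theta$ raises the cohomological degree by $2e\ge0$.
Then $\Theta$ is represented by a cycle of dimension $\dim W-e$.
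Hence the image of $\Theta_*$ is supported in codimension $e$.

By the K\"unneth formula and the weak Lefschetz theorem,
$H^{2m}(X\times X,\Q)$ is spanned by three kinds of classes:
\begin{itemize}
\item[(a)] the algebraic classes $h^i\times h^{m-i}$;
\item[(b)] when $m$ is even, the classes $\alpha\times h^{m/2}$
and $h^{m/2}\times\alpha$ with $\alpha\in H^m(X,\Q)$;
\item[(c)] the classes in $H^m_{\prim}(X,\Q)^{\otimes2}$.
\end{itemize}
Each of them lies in the image of a correspondence
that raises the degree by at least $2[m/2]$.
For (a) the source is a point, and for (b) it is $X$.
For (c) we use Main Theorem\,(2).
This proves (1).

Let $X^{[2]}$ be the Hilbert square of $X$,
and $\LL$ the Lefschetz motive.
Building on the work of Galkin and Shinder \cite{GS},
Laterveer \cite{La} proved the isomorphism of rational Chow motives
$$
\mathfrak h(X^{[2]})\ \cong\ \bigl(\mathfrak h(F)\otimes\LL^2\bigr)\ \oplus\
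\bigoplus_{i=0}^m\mathfrak h(X)\otimes\LL^i .
$$
The blow-up of $X\times X$ along the diagonal is a double cover of $X^{[2]}$.
By the blow-up formula, $\mathfrak h(F)\otimes\LL^2$ is therefore a direct summand of
$$
\mathfrak h(X\times X)\ \oplus\ \bigoplus_{i=1}^{m-1}\mathfrak h(X)\otimes\LL^i .
$$
Thus $H^{2m-4}(F,\Q)$ is spanned by the images under correspondences
of $H^{2m}(X\times X,\Q)$ and of the groups $H^{2m-2i}(X,\Q)$.
By the proof of (1), the contribution of $X\times X$
lies in the images of correspondences that raise the degree by at least $2[m/2]-4$.
If $2i\ne m$, the group $H^{2m-2i}(X,\Q)$ is algebraic,
and its image is supported in codimension $m-2$.
If $2i=m$, the correspondence raises the degree by $m-4$.
In all cases the image is supported in codimension $[m/2]-2$, which proves (4).
\end{proof}

Table~\ref{tab:cubic} compares three codimensions for $H^{2m}(X\times X,\Q)$.
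The first is obtained by applying \eqref{eq:lewis} to both factors,
the second is that of Theorem~\ref{thm:cubic},
and the third is the Hodge coniveau $2[(m+1)/3]$.
The second exceeds the first for all $m\ge50$.

\begin{table}[ht]
\begin{tabular}{|r|r|r|r|}
\hline
$m$ & linear subspaces in $X$ & Theorem~\ref{thm:cubic} & conjecture\\
\hline
$50$ & $24$ & $25$ & $34$\\
$100$ & $38$ & $50$ & $66$\\
$1000$ & $142$ & $500$ & $666$\\
$10000$ & $478$ & $5000$ & $6666$\\
\hline
\end{tabular}
\medskip
\caption{Codimension of the support of $H^{2m}(X\times X,\Q)$}
\label{tab:cubic}
\end{table}

We end with the question left open by these results.
Paranjape's conjecture predicts that
the cycles in Theorem~\ref{thm:cubic}\,(2) are already zero on $X$.
This does not follow from the vanishing of their squares:
on an elliptic curve, every zero-cycle $z$ of degree zero satisfies $z\times z=0$.
We have proved more, namely that all products $z\times z'$ vanish in a range,
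and this does fail for elliptic curves.
We do not know whether this stronger property forces the cycles themselves to vanish.
If it does, then $H^m_{\prim}(X,\Q)$ is supported in codimension about $m/4$,
by Corollary~\ref{cor:cyl}.

\begin{thebibliography}{99}

\bibitem{BL}
O.~Benoist and S.~Lerbet,
\emph{Separating components of real algebraic varieties by cohomological invariants},
arXiv:2610.18562.

\bibitem{BS}
S.~Bloch and V.~Srinivas,
\emph{Remarks on correspondences and algebraic cycles},
Amer. J. Math. 105 (1983), 1235--1253.

\bibitem{BrS}
T.~Browning and W.~Sawin,
\emph{A geometric version of the circle method},
Ann. of Math. 191 (2020), 893--948.

\bibitem{Bu}
A.~Burel,
\emph{Equidistribution of curves in hypersurfaces of low degree},
arXiv:2611.17120.

\bibitem{SGA}
P.~Deligne and N.~Katz,
\emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II} (SGA 7 II),
Lecture Notes in Math. 340, Springer, 1973.

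\bibitem{ELV}
H.~Esnault, M.~Levine and E.~Viehweg,
\emph{Chow groups of projective varieties of very small degree},
Duke Math. J. 87 (1997), 29--58.

\bibitem{Fu}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{GS}
S.~Galkin and E.~Shinder,
\emph{The Fano variety of lines and rationality problem for a cubic hypersurface},
arXiv:1405.5154.

\bibitem{Gr}
A.~Grothendieck,
\emph{Hodge's general conjecture is false for trivial reasons},
Topology 8 (1969), 299--303.

\bibitem{HI}
A.~Hirschowitz and J.~N.~Iyer,
\emph{Hilbert schemes of fat $r$-planes and the triviality of Chow groups
of complete intersections},
Contemp. Math. 522, Amer. Math. Soc., 2010.
Numbering as in arXiv:0903.5018.

\bibitem{Ka}
B.~Kahn,
\emph{Some remarks on the smash-nilpotence conjecture},
arXiv:2311.14362.

\bibitem{La}
R.~Laterveer,
\emph{A remark on the motive of the Fano variety of lines of a cubic},
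Ann. Math. Qu\'e. 41 (2017), 141--154.

\bibitem{Le}
J.~D.~Lewis,
\emph{Cylinder homomorphisms and Chow groups},
Math. Nachr. 160 (1993), 205--221.

\bibitem{Ot}
A.~Otwinowska,
\emph{Remarques sur les groupes de Chow des hypersurfaces de petit degr\'e},
C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999), 51--56.

\bibitem{Pa}
K.~H.~Paranjape,
\emph{Cohomological and cycle-theoretic connectivity},
Ann. of Math. 139 (1994), 641--660.

\bibitem{Sh}
I.~Shimada,
\emph{Vanishing cycles, the generalized Hodge conjecture and Gr\"obner bases},
arXiv:math/0311180.

\bibitem{SK}
T.~Shioda and T.~Katsura,
\emph{On Fermat varieties},
T\^ohoku Math. J. 31 (1979), 97--115.

\bibitem{Vi}
C.~Vial,
\emph{Algebraic cycles and fibrations},
Doc. Math. 18 (2013), 1521--1553.

\bibitem{Voe}
V.~Voevodsky,
\emph{A nilpotence theorem for cycles algebraically equivalent to zero},
Internat. Math. Res. Notices (1995), no.~4, 187--198.

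\bibitem{Vo94}
C.~Voisin,
\emph{Remarks on zero-cycles of self-products of varieties},
in: Moduli of vector bundles,
Lecture Notes in Pure and Appl. Math. 179, Dekker, 1996, 265--285.

\bibitem{Vo96}
C.~Voisin,
\emph{Sur les groupes de Chow de certaines hypersurfaces},
C. R. Acad. Sci. Paris S\'er. I Math. 322 (1996), 73--76.

\bibitem{Vo10}
C.~Voisin,
\emph{Coniveau 2 complete intersections and effective cones},
Geom. Funct. Anal. 19 (2010), 1494--1513.

\bibitem{VoB}
C.~Voisin,
\emph{Chow rings, decomposition of the diagonal, and the topology of families},
Ann. of Math. Stud. 187, Princeton Univ. Press, 2014.

\bibitem{Vo15}
C.~Voisin,
\emph{The generalized Hodge and Bloch conjectures are equivalent
for general complete intersections, II},
J. Math. Sci. Univ. Tokyo 22 (2015), 491--517.

\end{thebibliography}

\end{document}
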